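\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{main}{Main Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\KC}{K_{\mathrm C}}
\newcommand{\vint}[1]{\langle #1\rangle}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Non-uniqueness for the Landau equation below $L^{3/2}$]{Non-uniqueness of $H$-Solutions below $L^{3/2}$ for the Homogeneous Landau Equation with Nearly Radial Potentials}
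\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $H$-solutions of the space-homogeneous Landau equation in $\R^3$ need not be unique. The equation is the unforced, single-species one associated with a smooth pair potential. The potential is not radial, but it can be taken arbitrarily close to a given radial one. The resulting kernel is comparable to the Coulomb kernel, has the same homogeneity, and coincides with it outside a cone of arbitrarily small solid angle. For each $p<3/2$ we construct such a kernel for which the data with two $H$-solutions are dense among the nonnegative functions of weighted $L^p$. The proof transmits a sign through an infinite sequence of cold Maxwellian beams. The exactly radial case remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the space-homogeneous Landau equation in $\R^3$,
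\begin{equation}\label{eq:landau}
\partial_t f=\nabla\cdot\big(A[f]\nabla f-f\nabla a[f]\big),\qquad f|_{t=0}=f^{in},
\end{equation}
where $A[f]=K_w*f$, $a[f]=\Tr A[f]$, and
\begin{equation}\label{eq:kernel}
K_w(z)=\frac1{8\pi^2}\int_{S^2}w(k)\,k\otimes k\;\delta(k\cdot z)\,d\sigma(k)
\end{equation}
for a smooth, even, positive function $w$. This is the equation that the formal weak-coupling limit attaches to a real even pair potential $V$. Indeed, that limit gives a multiple of the kernel $\int|\widehat V(\xi)|^2\,\xi\otimes\xi\,\delta(\xi\cdot z)\,d\xi$ (see for instance \cite{PS}), which is \eqref{eq:kernel} with
\begin{equation}\label{eq:wV}
w(k)=c\int_0^\infty|\widehat V(\varrho k)|^2\varrho^3\,d\varrho .
\end{equation}
A radial potential gives a constant $w$. The choice $w\equiv1$ is the Landau--Coulomb equation, with kernel
\[
\KC(z)=\frac1{8\pi|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
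\]
For every $w$, equation \eqref{eq:landau} has the usual conservation laws, the $H$-theorem, the Maxwellian equilibria, and the two scaling symmetries $f\mapsto\lambda_1f(\lambda_1t,\lambda_2v)$ of the Coulomb case.

For $w\equiv1$, Gualdani and Sun \cite{GuSu} proved uniqueness in a critical class based on $L^{3/2}$. They point to the uniqueness of $H$-solutions, and to data in $L^p$ with $p<3/2$, as the main questions left open. We show that for $p<3/2$ uniqueness fails for kernels that differ from $\KC$ only on a thin cone.

\begin{main}
Let $1\le p<3/2$. There is $\Lambda=\Lambda(p)$ such that for every $\delta>0$ there is a smooth even function $w\ge1$ on $S^2$ with the following properties.

\noindent\emph{(a)} $\|w-1\|_{L^1(S^2)}\le\delta$ and $\KC\le K_w\le\Lambda\KC$. Moreover $K_w=\KC$ outside a cone of solid angle at most $\delta$.

\noindent\emph{(b)} For every $k_0\ge0$, the data for which \eqref{eq:landau} has two different global $H$-solutions are dense among the nonnegative functions of $L^p_{k_0}(\R^3)$. The data can be taken positive, smooth away from the origin, and bounded by $C(1+|v|^{-\alpha})e^{-|v|^2}$ with $\alpha<3/p$. The two solutions differ along a sequence of times tending to $0$.

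Part \emph{(b)} remains true, with the same data, if $w$ is replaced by any smooth even $\tilde w$ with $\|\tilde w-w\|_{C^1(S^2)}\le1/2$.
\end{main}

In particular, non-uniqueness occurs arbitrarily close to equilibrium, and it holds on an open set of kernels. In terms of the potential the result reads as follows.

\begin{cor}\label{cor:V}
Let $V_0\ne0$ be a real radial Schwartz function, and let $1\le p<3/2$, $j\in\mathbb N$ and $\delta>0$. There is a real even Schwartz function $V$ with $\|V-V_0\|_{H^j}\le\delta$ whose Landau equation has property \emph{(b)}.
\end{cor}

We recall the notion of solution, due to Villani \cite{V98}. Write $K=K_w$, $U=\Tr K$, $z=v-v_*$, $f_*=f(v_*)$ and $|Y|_K^2=Y\cdot K(z)Y$. Set
\[
H(f)=\int f\log f,\qquad D(f)=2\iint\big|(\nabla-\nabla_*)\sqrt{ff_*}\big|_K^2,
\]
with $D(f)=\infty$ unless $\sqrt f\in H^1_{loc}$, and
\[
\CL\varphi=(\nabla-\nabla_*)\cdot\big(K(\nabla\varphi-\nabla\varphi_*)\big)
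=K:(\nabla^2\varphi+\nabla^2\varphi_*)+2\nabla U\cdot(\nabla\varphi-\nabla\varphi_*).
\]
A function $f^{in}\ge0$ is \emph{admissible} if it is nonzero and $f^{in}(1+|v|^2+|\log f^{in}|)\in L^1$. An \emph{$H$-solution} is a weakly continuous map $f:[0,\infty)\to L^1$, with $f\ge0$ and $f(0)=f^{in}$, that conserves mass, momentum and energy and satisfies
\begin{gather}
H(f(t))+\int_0^tD(f)\,dt'\le H(f^{in}),\label{eq:entropy}\\
\int\big(f(t)-f^{in}\big)\varphi=\frac12\int_0^t\!\!\iint ff_*\,\CL\varphi\,dt'\label{eq:weak}
\end{gather}
for all $t\ge0$ and $\varphi\in C_c^2(\R^3)$. The last integral converges absolutely by Lemma \ref{lem:H}(a).

For the Coulomb kernel, Desvillettes \cite{D15} showed that $H$-solutions are weak solutions in the usual sense. Guillen and Silvestre \cite{GS} ruled out blow-up. Solutions that are smooth for $t>0$ are now known for rough data \cite{GGL,Ji,DGGL}, and \cite{Xu} gives an a priori $L^\infty$ bound at positive times in terms of mass, energy and entropy. Uniqueness is known in $L^1_tL^\infty_v$ \cite{F10}, in classes based on $L^p$ with $p>3/2$ \cite{CG,GL}, at or near the critical level \cite{GuSu,HJL}, and in weak-strong form \cite{T}. These results leave open a bifurcation at $t=0$ from supercritical data, a possibility discussed in \cite{Ji,T}.

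In the negative direction, L\"u \cite{Lu} obtains non-unique weak solutions of a Landau-type equation on the torus after adding a rough divergence-free drift. Gismondi, Golding and Novack \cite{GGN} find a threshold between rigidity and flexibility for the isotropic Landau model. Neither work concerns $H$-solutions of \eqref{eq:landau}. To our knowledge, non-uniqueness of $H$-solutions has not been shown before for any equation of the form \eqref{eq:landau}.

\smallskip
\noindent{\bf Methodology.}
The datum contains infinitely many pairs of cold Maxwellian beams. The pair of generation $n$ sits at distance $2^{-n}$ from the origin and has width of order $\theta2^{-n}$, with $\theta\ll1$. We add to $w\equiv1$ two bumps of angular width $\theta$. Each bump changes the kernel only in a thin band around a plane, so it couples only those beams whose relative velocity lies in that band.

The first band couples the two beams of each generation and makes their relative position unstable. In suitable units, their relative displacement $x$ and their energy $E$ satisfy
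\[
\dot x\approx8x,\qquad \dot E\le12x^2+4E+\text{small terms}.
\]
It is essential that $4<8$. The band heats a beam in one direction only, which alone would give the rate $12$. Collisions inside the beam are much faster and share this heat among three directions. The second band couples generation $n+1$ weakly to generation $n$. When the faster generation $n+1$ flies apart, it gives generation $n$ a kick that decides the sign of its displacement. A sign imposed at generation $N$ therefore reaches generation $0$ without loss, and we let $N\to\infty$.

Several ideas come from elsewhere. Designing a nonlinearity so that it runs a self-similar circuit goes back to Tao's averaged Navier--Stokes equation \cite{Tao}. Non-uniqueness through a choice that alternates along a sequence of scales appears in the work of Palasek \cite{P} and of Coiculescu and Palasek \cite{CP}. Our reduction to finitely many moments combines Villani's use of the entropy dissipation with a relative entropy argument in the spirit of \cite{Yau}. It applies to every $H$-solution and needs no further regularity.

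The limits of the result should be stated plainly. We do not decide the case $w\equiv1$. The constant $\Lambda$ is large, so $K_w-\KC$ is small in $L^q(S^2)$ for $q<\infty$ but not uniformly. We do not prove that the two solutions are smooth for $t>0$, and we do not extend the uniqueness theorem of \cite{GuSu} to $K_w$. For the Coulomb problem, the theorem excludes any proof of uniqueness below $L^{3/2}$ that rests only on the conservation laws, the $H$-theorem, scaling, smoothness of the kernel away from $0$, and two-sided Coulomb bounds.

\medskip
\noindent{\bf Notation:} We write $\vint v=(1+|v|^2)^{1/2}$ and $\|h\|_{L^p_{k_0}}=\|\vint v^{k_0}h\|_{L^p}$. The ball $B(0,R)$ is denoted $B_R$, and $A\sim B$ means that $A/B$ is bounded above and below by positive constants. A star denotes evaluation at $v_*$. The conventions for constants in the construction are fixed in Section \ref{sec:setup}.

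\section{Technical Lemmas}

Throughout, $K=K_w$ with $w\ge1/2$. By \eqref{eq:kernel}, $K$ is smooth away from $0$, even, and homogeneous of degree $-1$, and
\begin{equation}\label{eq:Kprop}
K(z)z=0,\qquad\nabla\cdot K=\nabla U,\qquad K\ge\tfrac12\KC .
\end{equation}
If $Z(v,v_*)$ is a $C^1$ vector field with compact support in $\{v\neq v_*\}$, integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:dual}
\Big|\iint ff_*\,(\nabla-\nabla_*)\cdot(KZ)\Big|^2\le2D(f)\iint ff_*|Z|_K^2 .
\end{equation}

\begin{lem}\label{lem:H}
\emph{(a)} If $f$ is admissible, then $\|\sqrt f\|^2_{H^1(B_R)}\le C(1+D(f))$. Here $C$ depends on $R$, $K$, the mass of $f$, and upper bounds for its energy and entropy.

\noindent\emph{(b)} Every admissible datum has an $H$-solution.

\noindent\emph{(c)} Let $f^j$ be $H$-solutions such that $f^j(0)$ converges in $L^1_2$ to an admissible $f^{in}$ and $H(f^j(0))\to H(f^{in})$. Then a subsequence converges, weakly in $L^1$ for every $t$, to an $H$-solution with datum $f^{in}$.
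\end{lem}

For the Coulomb kernel this is contained in \cite{V98,D15}. Appendix \ref{app} gives a proof for general $w$. By (a), $H$-solutions lie in $L^1_{loc}([0,\infty);L^3_{loc})$. Since $|\CL\varphi|\le C/|z|$ for $\varphi\in C_c^2$, the integral in \eqref{eq:weak} converges absolutely.

\begin{lem}\label{lem:CS}
Let $f$ be an $H$-solution. Put $\CD(t)=\int_0^tD(f)$ and $J[\varphi]=\iint ff_*|\nabla\varphi-\nabla\varphi_*|_K^2$.

\noindent\emph{(a)} If $\varphi\in C_c^2$ and $\kappa=\kappa(|z|)$ is smooth with values in $[0,1]$, then for almost every time
\[
\Big|\iint ff_*\,\kappa\,\CL\varphi\Big|^2\le2D(f)\iint ff_*\,\kappa\,|\nabla\varphi-\nabla\varphi_*|_K^2 .
\]
\emph{(b)} If $\varphi\in C^2$ has bounded Hessian, then
\[
\Big|\int\big(f(t)-f(0)\big)\varphi\Big|^2\le\CD(t)\int_0^tJ[\varphi]\,dt' .
\]
\end{lem}

\begin{proof}
Since $K(z)z=0$, the operator $K(\nabla-\nabla_*)$ annihilates functions of $|z|$ and of $|v|^2+|v_*|^2$. Apply \eqref{eq:dual} to $Z=\tilde\kappa\,(\nabla\varphi-\nabla\varphi_*)$, where $\tilde\kappa$ is a cutoff in these two variables, and let $\tilde\kappa$ increase to $\kappa$. This proves (a). With \eqref{eq:weak} it gives (b) for compactly supported $\varphi$.

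In general, cut $\varphi$ off at $|v|\sim R$. The Hessians stay bounded, so the integrand of $J$ is at most $Cff_*|z|$. The energy is bounded, and we may let $R\to\infty$ by dominated convergence.
\end{proof}

The next lemma produces a thin band with any prescribed profile.

\begin{lem}\label{lem:band}
Let $\bar z\ne0$, let $\bar k\perp\bar z$ be a unit vector, and let $0\le\phi\in C_c^\infty(\R)$. For small $\theta>0$ there is a smooth even $w^\theta\ge0$ such that $K^\theta=K_{w^\theta}$ and $U^\theta=\Tr K^\theta$ have the following properties, with $C$ independent of $\theta$.

\noindent\emph{(a)} $\|w^\theta\|_{L^1}\le C\theta$, and $K^\theta(z)=0$ if $|\bar k\cdot z|\ge C\theta|z|$. Moreover
\[
|K^\theta(z)|\le\frac C{|z|},\qquad|\nabla U^\theta(z)|\le\frac C{\theta|z|^2}.
\]
\emph{(b)} For $\theta|\eta|\le|\bar z|/2$, the function $\eta\mapsto U^\theta(\bar z+\theta\eta)-\phi(\bar k\cdot\eta)$ and its gradient are bounded by $C\theta(1+|\eta|)$.
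\end{lem}

\begin{proof}
Let $e$ be a unit vector orthogonal to $\bar z$ and $\bar k$, and fix $0\le\psi\in C_c^\infty(\R)$ with $\int\psi=1$. Define
\[
K^\theta(z)=\theta\iint\phi(y)\psi(y')\,k\otimes k\;\delta(k\cdot z)\,dy\,dy',\qquad k=\bar k-\theta y\frac{\bar z}{|\bar z|^2}+\theta y'e .
\]
The map $(y,y')\mapsto k/|k|$ is a chart of a hemisphere, and $k\otimes k\,\delta(k\cdot z)$ is even and homogeneous of degree one in $k$. Hence $K^\theta$ has the form \eqref{eq:kernel} with a smooth even weight of mass $O(\theta)$.

Put $\zeta=z\cdot\bar z/|\bar z|^2$, so that $k\cdot z=\bar k\cdot z-\theta y\zeta+\theta y'e\cdot z$. This gives the claim on the support. On the support, $|\zeta|\ge c|z|$ or $|e\cdot z|\ge c|z|$. In the first case we integrate in $y$ and get
\[
K^\theta(z)=\frac1{|\zeta|}\int\phi(y)\psi(y')\,k\otimes k\,dy',\qquad y=\frac{\theta^{-1}\bar k\cdot z+y'e\cdot z}{\zeta}.
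\]
In the second case we integrate in $y'$ instead. The bounds in (a) follow.

For $z=\bar z+\theta\eta$ as in (b) we have $\zeta\in[\frac12,\frac32]$. The last formula shows that $U^\theta(z)=\mathcal U(\bar k\cdot\eta,\theta\eta,\theta)$, where $\mathcal U$ is smooth, is compactly supported in its first variable, and satisfies $\mathcal U(y,0,0)=\phi(y)$. The mean value theorem gives (b).
\end{proof}

Finally, we need a stable form of the classification of equilibria. Let $\Omega_e=(e\times(\eta-\eta_*))\cdot(\nabla_\eta-\nabla_{\eta_*})$ for a unit vector $e$.

\begin{lem}\label{lem:gauss}
Given $\bar E,\delta>0$ there is $\delta'>0$ with the following property. Let $\mu\ge0$ be a measure on $\R^3$ with $|\mu(\R^3)-1|\le\delta'$ and $\int|\eta|^2d\mu\le\bar E$. Assume that
\[
\Big|\iint\Omega_e\zeta\,d\mu(\eta)\,d\mu(\eta_*)\Big|\le\delta'\|\zeta\|_{L^\infty}
\]
for all unit vectors $e$ and all $\zeta\in C^1_c(B_{1/\delta'}\times B_{1/\delta'})$. Then, in the bounded Lipschitz distance, $\mu$ is within $\delta$ of the Gaussian probability measure with mean $\int\eta\,d\mu$ and covariance $TI$, for some $0\le T\le\frac13\int|\eta|^2d\mu$.
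\end{lem}

\begin{proof}
Suppose that measures $\mu^j$ satisfy the hypotheses with $\delta'=1/j$ but not the conclusion. A subsequence converges narrowly to a probability measure $\mu$. The first moments converge, and $\int|\eta|^2d\mu\le\liminf\int|\eta|^2d\mu^j$.

The measure $\mu\otimes\mu$ is invariant under rotations of $\eta-\eta_*$ at fixed $\eta+\eta_*$. Hence $\hat\mu(a+b)\hat\mu(a-b)$ is radial in $b$. Differentiating twice at $b=0$ gives $\nabla^2\log\hat\mu(a)=-T(a)I$ near $a=0$. The symmetry of third derivatives, in the sense of distributions, forces $T$ to be constant. So $\mu$ has the moments of a Gaussian with covariance $TI$, and it is that Gaussian. The choice $T_j=\min\{T,\frac13\int|\eta|^2d\mu^j\}\to T$ gives a contradiction.
\end{proof}

\section{{\it A Priori} Estimates}

\subsection{The kernel and the data}\label{sec:setup}
Fix $\alpha\in(2,3)$ with $\alpha<3/p$, and put
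\[
m=2^{\alpha-3}\in(\tfrac12,1),\qquad\nu=2^{-\alpha}<\tfrac14 .
\]
These will be the ratios of the masses and of the time scales of consecutive generations. Four parameters are chosen in this order: a small $\eps$, a large $L$, a small $\theta$, and a large integer $n_0$. We write
\[
\tau=\frac1{8\nu}\log\frac1\eps,\qquad\ell=\log\frac1\theta .
\]
The constants $c$, $C$ and those in $O(\cdot)$ depend only on $\alpha$ and on the fixed cutoffs and profiles. The constants $C_*$ may also depend on $\eps$ and $L$, but on nothing else.

The beams are centered at $u_j=2^{-j}e_1$ and $u_j'=2^{-j}e_2$. For such a center $u$ we put $\CB(u)=B(u,r|u|)$, with $r=1/50$. Let
\[
z_1=u_0-u_0',\quad k_1=\tfrac1{\sqrt2}(1,1,0),\qquad z_2=u_0-u_1',\quad k_2=\tfrac1{\sqrt5}(1,2,0).
\]
Then $k_i\perp z_i$ and $c_{12}:=k_1\cdot k_2>0$.

Let $\phi_1(y)=y^2b(y/L)$, where $b\in C_c^\infty(\R)$ is even, equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Then
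\begin{equation}\label{eq:phi1}
|\phi_1'(y)-2y|\le Cy^2/L,\qquad\phi_1(y)+y\phi_1'(y)\le3y^2 .
\end{equation}
Let $\phi_2\ge0$ be smooth, even and supported in $[-1,1]$, with $\phi_2'<0$ on $(0,1)$. Let $K^{(i)}$ be the kernel given by Lemma \ref{lem:band} for $(z_i,k_i,\phi_i)$. Let $K^{(0)}=K_{w_0}$, where $w_0$ is any smooth even function with $\|w_0-1\|_{C^1}\le1/2$. Our kernel is
\begin{equation}\label{eq:K}
K=K^{(0)}+\eps^{-1}K^{(1)}+K^{(2)} .
\end{equation}
With $U^{(0)}=\Tr K^{(0)}$, it satisfies
\begin{equation}\label{eq:Kbounds}
|K|\le\frac{C_*}{|z|},\qquad|\nabla U|\le\frac{C_*}{\theta|z|^2},\qquad|z|\,U^{(0)}+|z|^2|\nabla U^{(0)}|\le C .
\end{equation}

\begin{lem}\label{lem:nonres}
Let $\theta$ be small, $u\in\{u_0,u_0'\}$ and $v\in\CB(u)$. If $v_*\in B_{1/3}$, then $K^{(1)}$ and $K^{(2)}$ vanish near $v-v_*$. The same holds if $v_*\in\CB(\tilde u)$ for a center $\tilde u\ne u$, with these exceptions: $\{u,\tilde u\}=\{u_0,u_0'\}$ for $K^{(1)}$, and $(u,\tilde u)=(u_0,u_1')$ or $(u_0',u_{-1})$ for $K^{(2)}$.
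\end{lem}

\begin{proof}
We have $k_1\cdot u_j=k_1\cdot u_j'=2^{-j}/\sqrt2$ and $k_2\cdot u_j=k_2\cdot u_{j+1}'=2^{-j}/\sqrt5$. So, apart from the exceptions, $|k_i\cdot(u-\tilde u)|\ge\frac15\max\{1,|\tilde u|\}$. Also $k_i\cdot u\ge1/\sqrt5$. In all the stated cases it follows that $|k_i\cdot z|\ge|z|/20$, and Lemma \ref{lem:band}(a) applies.
\end{proof}

We turn to the data. Fix the following smooth functions on $\R^3\setminus\{0\}$.
\begin{itemize}
\item $\rho>0$ is radial, $\rho(2v)=2\rho(v)$, and $\rho=1$ for $0.9\le|v|\le1.1$.
\item $\Psi\ge0$ satisfies $\Psi(v/2)=\Psi(v)$ for $|v|\le1.1$, and $\Psi=1$ for $|v|\ge1.1$. It equals $|v-u|^2$ on $\CB(u)$ for $u=u_0,u_0'$. Its only zeros are the points $u_j,u_j'$ with $j\ge0$.
\item $\gamma$ takes values in $[0,1]$, vanishes on $B_{1.1}$, and equals $1$ outside $B_2$.
\end{itemize}
Put
\[
F=(2\pi\eps\theta^2)^{-3/2}\rho^{-\alpha-2\gamma}\exp\Big(-\frac{\Psi}{2\eps\theta^2}\Big)\in L^1\cap L^p .
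\]
On $\CB(u_j)$ and $\CB(u_j')$, $j\ge0$, this function coincides with a Maxwellian of mass $m^j$ and temperature $4^{-j}\eps\theta^2$.

Let $g$ be smooth, positive, constant near $0$, and a multiple of $e^{-|v|^2}$ outside a ball. Such functions are dense among the nonnegative functions of $L^p_{k_0}$. The data in the Main Theorem are
\begin{equation}\label{eq:data}
g_{n_0}(v)=g(v)\Big(\gamma(2^{n_0}v)+\frac{2^{\alpha n_0}}{g(0)}F(2^{n_0}v)\Big).
\end{equation}
Since $\alpha<3/p$, we have $g_{n_0}\to g$ as $n_0\to\infty$, both in $L^p_{k_0}$ and in $L^1_2$. By scaling it is enough to prove non-uniqueness for
\[
f^{in}(v)=2^{-\alpha n_0}g_{n_0}(2^{-n_0}v)=\tilde g(v)G(v),\qquad
\tilde g(v)=\frac{g(2^{-n_0}v)}{g(0)},\quad G=F+g(0)2^{-\alpha n_0}\gamma .
\]
Let $\theta$ be small, independently of $g$, and then let $n_0$ be large. Then $\tilde g=1$ on $B_2$ and
\begin{gather}
|\nabla^i\log G|\le C|v|^{-i}\quad\text{for }|v|\ge1.1,\ i=1,2,\qquad\quad
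\int_{|v|\ge1.1}\frac{f^{in}}{|v|}\le\theta^2,\label{eq:outer1}\\
\|\nabla^2\log\tilde g\|_{L^\infty}^2\,\|f^{in}\|_{L^1}^{3/2}\,\big\||v|^2f^{in}\big\|_{L^1}^{1/2}\le1 .\label{eq:outer2}
\end{gather}
Indeed, for $|v|\ge1.1$ we have $F=F_0\rho^{-\alpha-2\gamma}$ with a constant $F_0$ that is exponentially small in $\theta^{-2}$. The first bound holds once $g(0)2^{-\alpha n_0}\le F_0$. As $n_0\to\infty$, the integral in \eqref{eq:outer1} tends to $\int_{|v|\ge1.1}F/|v|\le CF_0$, because $\alpha>2$. The left side of \eqref{eq:outer2} is a bounded multiple of $2^{(3-2\alpha)n_0}$. Nothing else about $g$ and $n_0$ will be used.

For an even integer $N\ge0$ and $\sigma=\pm1$ we perturb one beam of generation $N$:
\begin{equation}\label{eq:seed}
f^{in}_{N,\sigma}=f^{in}\Big(1+\sigma\tau\sqrt\eps\,\sgn\big(k_1\cdot(v-u_N)\big)\mathbf 1_{\CB(u_N)}\Big).
\end{equation}
We take $\eps$ so small that $\tau\sqrt\eps\le1$. Until the end of Proposition \ref{prop:sign}, $f$ denotes an arbitrary $H$-solution with datum $f^{in}_{N,\sigma}$. The functions
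\[
f_n(t,v)=\nu^nf(\nu^nt,2^{-n}v),\qquad n\ge0,
\]
are also $H$-solutions. In $f_n$, the beams of generation $n$ sit at $u_0$ and $u_0'$.

\subsection{Estimates of the dissipation and of the tails}
Fix $0\le n\le N$. By \emph{beam balls} we mean the balls $\CB(u_j)$ and $\CB(u_j')$ with $-n\le j\le1$. The smaller beams lie in $B_{0.3}$, and we will not need to follow them. Let $\omega$ be smooth with values in $[0,1]$, equal to $0$ on $B_{0.3}$ and to $1$ outside $B_{1/3}$. Put
\[
\Psi_n(v)=\Psi(2^{-n}v),\qquad\Theta=\omega^4\Psi_n,\qquad\chi=1+\omega^4(\rho^{-1}-1)\sim\vint v^{-1},
\]
and
\[
\CN(t)=\int f_n\chi,\qquad\CE(t)=\int f_n\chi\Theta,\qquad\CD(t)=\int_0^tD(f_n).
\]

\begin{prop}\label{prop:tails}
If $\theta$ is small, then for $0\le n\le N$ and $0\le t\le\eps\theta^2\tau$,
\[
\CN(t)\le C,\qquad\CE(t)\le C_*\theta^2\ell,\qquad\CD(t)\le C_*\ell .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a pointwise bound.} Put $G_n(v)=\nu^nG(2^{-n}v)$. We claim that each of the functions $\varphi=\chi$, $\chi\Theta$ and $\theta^2\omega^4\log G_n$ satisfies
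\begin{equation}\label{eq:pointwise}
|\nabla\varphi-\nabla\varphi_*|_K^2\le C_*(\Theta+\Theta_*)\chi\chi_* .
\end{equation}
Up to an additive constant, each has the form $\omega^4h$. By self-similarity and \eqref{eq:outer1},
\[
|\nabla h|\le C_*\chi\sqrt{\Psi_n},\qquad|\nabla^2h|\le C_*\chi^2\qquad\text{for }|v|\ge0.3 .
\]
On the shell $0.3\le|v|\le1/3$ we have $|h|\le C_*$ and $\Psi_n\ge c$. Therefore
\[
|\nabla\varphi|\le C_*\omega^3\chi\sqrt{\Psi_n},\qquad|\nabla^2\varphi|\le C_*\omega^2\chi^2 .
\]
On each beam ball $\CB(u)$, $\varphi$ is an affine function of $|v-u|^2$.

Let $\lambda=\max\{\vint v,\vint{v_*}\}$ and let $c_0>0$ be a small constant. If $|z|\ge c_0\lambda$, the left side of \eqref{eq:pointwise} is at most $C_*(\chi^2\Theta+\chi_*^2\Theta_*)/\lambda$, which suffices.

Suppose $|z|<c_0\lambda$, so that $\chi\sim1/\lambda$ on the segment $[v,v_*]$. If both points lie in one beam ball, then $\nabla\varphi-\nabla\varphi_*$ is parallel to $z$ and the left side vanishes. Otherwise neither point lies in the concentric half of a beam ball. Then $\Theta+\Theta_*\ge c\bar\omega^4$, where $\bar\omega=\max\{\omega,\omega_*\}$. If $\bar\omega=1$ or $|z|\le\bar\omega$, then $\omega\le C\bar\omega$ on the segment, and the Hessian bound gives $C_*|z|\bar\omega^4\lambda^{-4}\le C_*\bar\omega^4\lambda^{-3}$. In the remaining case both points lie in $B_{1/3}$, and the gradient bound gives $C_*\bar\omega^6/|z|\le C_*\bar\omega^5$. This proves \eqref{eq:pointwise}. In the notation of Lemma \ref{lem:CS}, applied to $f_n$, we obtain
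\begin{equation}\label{eq:J}
J[\varphi]\le C_*\CE\CN .
\end{equation}

\emph{Step 2: the initial values.} On the shell $S_j=\{0.55\le2^j|v|\le1.1\}$, $j\ge-n$, we have
\[
\int_{S_j}f_n(0)\le Cm^j,\qquad\int_{S_j}f_n(0)\Psi_n\le Cm^j\theta^2,\qquad\chi\sim\min\{1,2^j\}.
\]
Since $m<1<2m$, the series $\sum_{j\in\mathbb Z}m^j\min\{1,2^j\}$ converges. By \eqref{eq:outer1}, the region $|v|\ge1.1\cdot2^n$ contributes at most $C2^{(2-\alpha)n}\theta^2$ to $\CN(0)$ and to $\CE(0)$. Hence $\CN(0)\le C$ and $\CE(0)\le C\theta^2$.

Let $\tilde g_n(v)=\tilde g(2^{-n}v)$ and $M=\tilde g_nG_n^{\,\omega^4}$, and consider the relative entropy
\[
\CH(t)=\int\Big(f_n\log\frac{f_n}M-f_n+M\Big)\ge0 .
\]
At $t=0$ the integrand vanishes outside $B_{1/3}\cup\CB(u_{N-n})$. On this set $M\le1+G_n$ and $f_n(0)/M\le2\max\{1,G_n\}\le C_*\theta^{-3}|v|^{-\alpha}$. Summing over the shells $S_j$, $j\ge0$, gives $\CH(0)\le C_*\ell$.

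\emph{Step 3: Gronwall's lemma.} The left side of \eqref{eq:outer2} does not increase under the rescaling. Together with the conservation of mass and energy, this gives $J[\log\tilde g_n]\le C_*$. So $J[\log M]\le C_*(\theta^{-4}\CE\CN+1)$ by \eqref{eq:J}. The entropy inequality and Lemma \ref{lem:CS}(b) yield
\[
\CD(t)\le\CH(0)+\Big|\int\big(f_n(t)-f_n(0)\big)\log M\Big|\le\CH(0)+\frac12\CD(t)+\frac12\int_0^tJ[\log M].
\]
The function $\CN$ is continuous. As long as $\CN\le\CN(0)+1$ and $t\le\eps\theta^2\tau$, we therefore have
\[
\CD(t)\le C_*\ell+C_*\theta^{-4}\int_0^t\CE .
\]
Lemma \ref{lem:CS}(b) with $\varphi=\chi\Theta$ then gives
\[
\CE(t)\le C\theta^2+\theta^2\CD(t)+C_*\theta^{-2}\int_0^t\CE\le C_*\theta^2\ell+C_*\theta^{-2}\int_0^t\CE .
\]
Since $t\le\eps\theta^2\tau$, Gronwall's lemma gives the bounds on $\CE$ and $\CD$. Finally, Lemma \ref{lem:CS}(b) with $\varphi=\chi$ gives $|\CN(t)-\CN(0)|\le C_*\theta^2\ell$. For small $\theta$ this is less than $1$, so the restriction on $\CN$ holds on the whole interval.
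\end{proof}

\subsection{Estimates of the moments}
Let $\beta\in C_c^\infty(B_r)$ be radial, with values in $[0,1]$ and equal to $1$ on $B_{r/2}$. For $n\ge0$ and $s\ge0$ define a measure $\mu_n(s)$ by
\[
\int q\,d\mu_n(s)=\int f_n(\eps\theta^2s,v)\,\beta(v-u_0)\,q\Big(\frac{v-u_0}\theta\Big)\,dv .
\]
Define $\mu_n'(s)$ in the same way with $u_0'$. In the function $f_n(\eps\theta^2s)$, the beam at $u_1'$ is described by $m\,\mu_{n+1}'(s/\nu)$ in the variable $2(v-u_1')/\theta$. The beam at $u_{-1}$ is described by $m^{-1}\mu_{n-1}(\nu s)$ in the variable $(v-u_{-1})/(2\theta)$.

We call a function of $s$ \emph{negligible} if its norm in $L^1(0,\tau)$ tends to $0$ with $\theta$, at a rate that depends only on $\alpha,\eps,L$. For a function $W(\eta,\tilde\eta)$ write
\[
\CI(W,q;\mu,\tilde\mu)=\iint\Big(\frac13W\Delta q+2\nabla_\eta W\cdot\nabla q\Big)\,d\mu(\eta)\,d\tilde\mu(\tilde\eta).
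\]
The three interactions that survive are
\[
W_1=\phi_1\big(k_1\cdot(\eta-\tilde\eta)\big),\quad
W_+=\eps m\,\phi_2\big(k_2\cdot(\eta-\tfrac12\tilde\eta)\big),\quad
W_-=\frac\eps{2m}\,\phi_2\big(k_2\cdot(\tilde\eta-\tfrac12\eta)\big).
\]

\begin{prop}\label{prop:moments}
Let $0\le n\le N$ and $q\in\{1,\eta_1,\eta_2,\eta_3,|\eta|^2\}$. On $(0,\tau)$, up to negligible functions,
\begin{align*}
\frac d{ds}\int q\,d\mu_n&=\CI(W_1,q;\mu_n,\mu_n')+\CI\big(W_+,q;\mu_n,\mu_{n+1}'(s/\nu)\big)+O(\eps)\Delta q,\\
\frac d{ds}\int q\,d\mu_n'&=\CI(W_1,q;\mu_n',\mu_n)+\CI\big(W_-,q;\mu_n',\mu_{n-1}(\nu s)\big)+O(\eps)\Delta q .
\end{align*}
The term with $W_-$ is absent if $n=0$. All the measures in these formulas have mass at most $C$.
\end{prop}

\begin{proof}
Let $u\in\{u_0,u_0'\}$, $\eta=(v-u)/\theta$ and $\varphi=\beta(v-u)q(\eta)$. Then $|\nabla\varphi|\le C(1+|\eta|)/\theta$ and $|\nabla^2\varphi|\le C/\theta^2$. By \eqref{eq:weak}, the derivative to be computed is $\frac12\eps\theta^2\iint f_nf_{n*}\CL\varphi$.

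Let $\CG$ be the union of $B_{1/3}$ and of the beam balls, each shrunk about its center by the factor $1/32$. Outside $\CG$ we have $\Theta\ge c$, and on $\CB(u)$ we have $\Theta=\theta^2|\eta|^2$. Proposition \ref{prop:tails} gives the bound on the masses, as well as
\begin{equation}\label{eq:tailbounds}
\int_{\R^3\setminus\CG}f_n\chi\le C_*\theta^2\ell,\qquad
\int_{\CB(u)}f_n|\eta|^2\le C_*\ell,\qquad
\int_{\CB(u)\setminus\CG}f_n(1+|\eta|)\le C_*\theta\ell .
\end{equation}
The same bounds hold for the beams at $u_1'$ and, if $n\ge1$, at $u_{-1}$, in their own variables. Let $\kappa(|z|)$ be a cutoff equal to $1$ for $|z|\le r/16$ and to $0$ for $|z|\ge r/8$. We split $\CL\varphi=\kappa\CL\varphi+(1-\kappa)\CL\varphi$.

\emph{Close pairs.} The quantity $|\nabla\varphi-\nabla\varphi_*|_K$ vanishes if both points lie in $B(u,r/2)$, or if both lie outside $\CB(u)$. For the other pairs with $|z|\le r/8$, both points lie in the shell $3r/8\le|v-u|\le9r/8$, which does not meet $\CG$. By Lemma \ref{lem:CS}(a) and \eqref{eq:tailbounds}, the contribution of $\kappa\CL\varphi$ has norm in $L^1(0,\tau)$ at most
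\[
C_*\,\CD(\eps\theta^2\tau)^{1/2}\big(\theta^2\cdot\theta^{-4}(\theta^2\ell)^2\big)^{1/2}\le C_*\theta\ell^{3/2}.
\]

\emph{Distant pairs.} By symmetry, the remaining contribution is
\[
\iint f_nf_{n*}\,(1-\kappa)\,\eps\theta^2\big(K:\nabla^2\varphi(v)+2\nabla U\cdot\nabla\varphi(v)\big).
\]
On the support of the integrand, $v\in\CB(u)$ and $|z|\ge c\vint{v_*}$. By \eqref{eq:Kbounds}, the factor multiplying $f_nf_{n*}$ is at most $C_*(1+|\eta|)\chi_*$. So by \eqref{eq:tailbounds} the pairs with $v\notin\CG$ or $v_*\notin\CG$ are negligible.

We are left with $v\in B(u,r/32)$ and $v_*\in\CG$. If $v_*\in B(u,r/32)$, then $\kappa=1$ and there is no contribution. Otherwise $\kappa=0$ and $\varphi=q(\eta)$ near $v$, and the factor equals
\[
\eps\Big(\frac13U\Delta q+2\theta\nabla U\cdot\nabla q\Big).
\]
The part coming from $K^{(0)}$ is $O(\eps)\chi_*\Delta q+O(\theta)(1+|\eta|)\chi_*$. It contributes $O(\eps)\Delta q$ and a negligible term.

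By Lemma \ref{lem:nonres}, $K^{(1)}$ and $K^{(2)}$ contribute only for the exceptional pairs listed there. Let $\tilde\eta$ be the variable of the second beam. Then
\[
\begin{array}{ll}
z=z_1+\theta(\eta-\tilde\eta)\ \text{ for }(u_0,u_0'),&z=-\big(z_1+\theta(\tilde\eta-\eta)\big)\ \text{ for }(u_0',u_0),\\[3pt]
z=z_2+\theta(\eta-\frac12\tilde\eta)\ \text{ for }(u_0,u_1'),\qquad&z=-2\big(z_2+\theta(\tilde\eta-\frac12\eta)\big)\ \text{ for }(u_0',u_{-1}).
\end{array}
\]
We use evenness, homogeneity and Lemma \ref{lem:band}(b), together with the mass factors $m^{\pm1}$. This replaces the kernels by $W_1$, $W_+$ and $W_-$. The error in the integrand is at most $C_*\theta(1+|\eta|+|\tilde\eta|)^2$, and its integral is at most $C_*\theta\ell$. Finally, the functions $W$ and their gradients are bounded by $C_*$. By \eqref{eq:tailbounds}, extending the integrals from the shrunken balls to the full measures changes them by negligible terms.
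\end{proof}

\subsection{The reduced system}
Define
\[
\xi_n=\int\eta\,d\mu_n,\qquad\xi_n'=\int\eta\,d\mu_n',\qquad x_n=k_1\cdot(\xi_n-\xi_n'),\qquad E_n=\int|\eta|^2\,d(\mu_n+\mu_n').
\]
Below, $o(1)$ refers to $\theta\to0$. At $s=0$ both measures have mass $1+o(1)$, and $E_n(0)\le6\eps$. By \eqref{eq:seed}, all the $\xi_n(0)$ and $\xi_n'(0)$ vanish, except for
\begin{equation}\label{eq:initial}
\xi_N(0)=\sigma\big(\sqrt{2/\pi}+o(1)\big)\eps\tau\,k_1 .
\end{equation}
The force between consecutive generations and their mean offset are
\begin{align*}
\Phi_n(s)&=\iint\phi_2'\big(k_2\cdot(\eta-\tfrac12\tilde\eta)\big)\,d\mu_n(s)(\eta)\,d\mu_{n+1}'(s/\nu)(\tilde\eta),\\
y_n(s)&=k_2\cdot\big(\xi_n(s)-\tfrac12\xi_{n+1}'(s/\nu)\big).
\end{align*}
We set $\Phi_{-1}=0$. Let $\Gamma(y,S)=\mathbb E\,\phi_2'(y+\sqrt SZ)$, where $Z$ is a standard normal variable.

\begin{prop}\label{prop:ode}
For every small $\eps$ there is $L$ such that the following holds for all small $\theta$. For $0\le n\le N$ there is $R_n\ge0$ with $\int_0^\tau R_n\le\eps^2$ such that, almost everywhere on $(0,\tau)$, we have $|\Phi_n|\le C$ and
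\begin{align}
\dot\xi_n&=4x_nk_1+2\eps m\,\Phi_n(s)\,k_2+O(R_n),\label{eq:xi}\\
\dot\xi_n'&=-4x_nk_1-\frac\eps{2m}\,\Phi_{n-1}(\nu s)\,k_2+O(R_n),\label{eq:xiprime}\\
\dot E_n&\le12x_n^2+5E_n+C\eps+R_n .\label{eq:E}
\end{align}
If $n<N$, then for almost every $s\le\nu\tau$ there is $S\in[0,E_n(s)+E_{n+1}(s/\nu)]$ with
\begin{equation}\label{eq:force}
\big|\Phi_n(s)-\Gamma(y_n(s),S)\big|\le R_n(s).
\end{equation}
\end{prop}

\begin{proof}
The bound on the masses in Proposition \ref{prop:moments} gives $|\Phi_n|\le C$. Taking $q=1$ shows that $\mu_n$ and $\mu_n'$ have mass $1+o(1)$, uniformly on $[0,\tau]$. Next take $q=|\eta|^2$ and add the two equations. With $y=k_1\cdot(\eta-\tilde\eta)$ we get, up to a negligible function,
\begin{equation}\label{eq:Eraw}
\dot E_n=4\iint\big(\phi_1(y)+y\phi_1'(y)\big)\,d\mu_n\,d\mu_n'+O\big(\eps(1+\sqrt{E_n})\big).
\end{equation}
By \eqref{eq:phi1} and $y^2\le2|\eta|^2+2|\tilde\eta|^2$, the right side is at most $25E_n+C\eps$. Hence $E_n\le\bar E:=e^{25\tau}$ on $[0,\tau]$, and this bound does not depend on $L$. By \eqref{eq:phi1} again,
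\[
\iint\phi_1'(y)\,d\mu_n\,d\mu_n'=2x_n+o(1)+O(\bar E/L).
\]
We fix $L$ so large that the last term has norm at most $\eps^2/2$ in $L^1(0,\tau)$. Taking $q=\eta_i$ now gives \eqref{eq:xi} and \eqref{eq:xiprime}.

It remains to use the collisions inside each beam. Fix $\delta>0$, and let $\delta'$ be given by Lemma \ref{lem:gauss}. Let $\zeta\in C_c^1(B_{1/\delta'}\times B_{1/\delta'})$, and let $\theta$ be so small that $\beta=1$ on the corresponding velocities. In the variables $v,v_*$ we have $\Omega_e=(e\times z)\cdot(\nabla-\nabla_*)$, and this vector field is divergence free. By \eqref{eq:Kprop}, $|(e\times z)\cdot Y|^2\le16\pi|z|^3|Y|_K^2$. Integration by parts gives
\[
\Big|\iint\Omega_e\zeta\,d\mu_n\,d\mu_n\Big|^2\le C\|\zeta\|_{L^\infty}^2(\theta/\delta')^3D\big(f_n(\eps\theta^2s)\big),
\]
and likewise for $\mu_n'$. By Proposition \ref{prop:tails},
\[
\int_0^\tau\theta^3D\big(f_n(\eps\theta^2s)\big)\,ds\le C_*\theta\ell .
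\]
So Lemma \ref{lem:gauss} applies for all $s\in(0,\tau)$ outside a set of measure $o(1)$. For such $s$, the measures $\mu_n$ and $\mu_n'$ are within $\delta$ of Gaussians with means $\xi_n,\xi_n'$ and temperatures $T,T'$ satisfying $T+T'\le E_n/3$.

The integrand in \eqref{eq:Eraw} is bounded and Lipschitz, with constants $C_*$. We replace the measures by the Gaussians and then use \eqref{eq:phi1}. The first term on the right of \eqref{eq:Eraw} is then at most
\[
12(x_n^2+T+T')+C_*\delta\le12x_n^2+4E_n+C_*\delta .
\]
Also $C\eps\sqrt{E_n}\le E_n+C\eps^2$. If $n<N$ and $s\le\nu\tau$, the same approximation is available for $\mu_{n+1}'(s/\nu)$. It gives $|\Phi_n-\Gamma(y_n,S)|\le C\delta$, where $S$ is the temperature of $\mu_n(s)$ plus a quarter of that of $\mu_{n+1}'(s/\nu)$.

On the exceptional sets of times, all the terms concerned are bounded by $C_*$. Choosing first $\delta$ and then $\theta$ small proves \eqref{eq:E} and \eqref{eq:force}.
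\end{proof}

\section{Non-uniqueness}

We now show that each generation passes its sign on to the next larger one. Define the amplitude of generation $n$ by
\[
X_n=e^{-8\tau}x_n(\tau).
\]

\begin{prop}\label{prop:sign}
Let $\eps$ be small, depending only on $\alpha$, and let $L$ and $\theta$ be as in Proposition \ref{prop:ode}. Then
\[
(-1)^n\sigma X_n\ge\eps^{3/2}\qquad\text{for }0\le n\le N .
\]
\end{prop}

\begin{proof}
\emph{Step 1: bounds valid for every generation.} By \eqref{eq:xi} and \eqref{eq:xiprime},
\begin{equation}\label{eq:x}
\dot x_n=8x_n+c_{12}\eps\Big(2m\Phi_n(s)+\frac1{2m}\Phi_{n-1}(\nu s)\Big)+O(R_n).
\end{equation}
The forces are bounded, so Duhamel's formula gives
\[
|X_n-x_n(0)|\le C\eps,\qquad|x_n(s)-X_ne^{8s}|\le C\eps\quad\text{on }[0,\tau].
\]
By \eqref{eq:initial}, $|X_n|\le C\eps\tau$. Since $\tau\to\infty$ as $\eps\to0$, we also get $\sigma X_N\ge\eps$. As $N$ is even, this proves the claim for $n=N$. Integrating \eqref{eq:xi}--\eqref{eq:E}, we find on $[0,\tau]$
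\begin{gather}
\xi_n(s)=\tfrac12X_ne^{8s}k_1+O(\eps\tau),\qquad\xi_n'(s)=-\tfrac12X_ne^{8s}k_1+O(\eps\tau),\label{eq:xiasym}\\
E_n(s)\le C\big(\eps e^{5s}+X_n^2e^{16s}\big).\label{eq:Easym}
\end{gather}
In particular, $|\xi_n(s)|+|\xi_n'(s)|\le C\eps\tau e^{8s}$.

\emph{Step 2: the smoothed force.} The function $\Gamma$ is continuous. It is odd and Lipschitz in $y$, uniformly in $S$. For $S>0$, let $g_S$ be the centered Gaussian density with variance $S$. Then
\[
\Gamma(y,S)=\int_0^1\phi_2'(y')\big(g_S(y-y')-g_S(y+y')\big)\,dy'<0\qquad\text{for }y>0 .
\]
Also $\Gamma(y,0)=\phi_2'(y)$. Hence $\Gamma\le0$ for $y\ge0$, and for every $S_0$ the function $\Gamma$ has a negative maximum on $[\frac14,\frac12]\times[0,S_0]$.

\emph{Step 3: induction.} Let $n<N$ and suppose that $\varsigma X_{n+1}\ge\eps^{3/2}$ with $\varsigma=\pm1$. We show that $-\varsigma X_n\ge\eps^{3/2}$. Since $x_n(0)=0$, equation \eqref{eq:x} gives
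\[
X_n=c_{12}\eps\int_0^\tau e^{-8s}\Big(2m\Phi_n(s)+\frac1{2m}\Phi_{n-1}(\nu s)\Big)ds+O(\eps^2).
\]
If $n\ge1$, then \eqref{eq:force} and Step 1 give
\[
|\Phi_{n-1}(\nu s)|\le C|y_{n-1}(\nu s)|+R_{n-1}(\nu s)\le C\eps\tau e^{8s}+R_{n-1}(\nu s).
\]
So the reaction of the larger generation contributes $O(\eps^2\tau^2)$. The times $s>\nu\tau$ contribute $O(\eps^2)$, because $e^{-8\nu\tau}=\eps$. Therefore
\begin{equation}\label{eq:Xn}
X_n=2mc_{12}\eps\int_0^{\nu\tau}e^{-8s}\Phi_n(s)\,ds+O(\eps^2\tau^2).
\end{equation}
For $s\le\nu\tau$, \eqref{eq:xiasym} gives
\[
y_n(s)=\bar y(s)+O(\eps\tau e^{8s}),\qquad\bar y(s)=\tfrac14c_{12}X_{n+1}e^{8s/\nu}.
\]
The function $\varsigma\bar y$ is positive. For small $\eps$ it is below $\frac14$ at $s=0$. At $s=\nu\tau$ it is at least $c\eps^{3/2-1/\nu}>\frac12$. Hence
\[
I=\{s:\tfrac14\le\varsigma\bar y(s)\le\tfrac12\}
\]
is an interval of length $\frac\nu8\log2$ inside $(0,\nu\tau)$. On $I$ we have $e^{8s/\nu}\le C\eps^{-3/2}$, and \eqref{eq:Easym} gives
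\[
E_{n+1}(s/\nu)\le C\big(\eps^{1/16}+1\big),\qquad E_n(s)\le C\big(\eps^{1/16}+\eps^{2-3\nu}\tau^2\big).
\]
So on $I$ the number $S$ in \eqref{eq:force} is bounded independently of $\eps$. By Step 2,
\[
-\varsigma\Phi_n(s)\ge c\,\mathbf 1_I(s)-C\eps\tau e^{8s}-R_n(s)\qquad\text{for almost every }s\le\nu\tau .
\]
We insert this in \eqref{eq:Xn} and use that $e^{-8s}\ge c\eps^{3\nu/2}$ on $I$. The result is
\[
-\varsigma X_n\ge c\,\eps^{1+3\nu/2}-C\eps^2\tau^2 .
\]
Since $1+3\nu/2<11/8$, the right side exceeds $\eps^{3/2}$ when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix $\eps$ as in Proposition \ref{prop:sign} and then $L$ as in Proposition \ref{prop:ode}. Both depend only on $\alpha$. Let $w$ be the weight of the kernel \eqref{eq:K} with $w_0\equiv1$. By Lemma \ref{lem:band}, $\|w-1\|_{L^1}\le C_*\theta$, and $K_w=\KC$ outside two bands of total solid angle at most $C_*\theta$. Since $w\ge1$, $K_w(z)z=0$ and $|K_w|\le C_*/|z|$, we have $\KC\le K_w\le\Lambda\KC$ with $\Lambda$ independent of $\theta$. Taking $\theta$ small proves (a). The kernel $K_{\tilde w}$ is \eqref{eq:K} with $w_0=1+\tilde w-w$, so the rest of the proof covers it as well.

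Fix $g$ and a large $n_0$. For each even $N$ and $\sigma=\pm1$, let $f^{N,\sigma}$ be an $H$-solution with datum \eqref{eq:seed}. We have $0\le f^{in}_{N,\sigma}\le2f^{in}$, and $f^{in}_{N,\sigma}=f^{in}$ outside the shrinking balls $\CB(u_N)$. So these data converge to $f^{in}$ in $L^1_2$, and their entropies converge to $H(f^{in})$. By Lemma \ref{lem:H}(c), a subsequence of $f^{N,\sigma}$ converges to an $H$-solution $f^\sigma$ with datum $f^{in}$.

By definition, $X_n=\int f(t_n)\varphi_n$, where $t_n=\nu^n\eps\theta^2\tau$ and $\varphi_n\in C_c^\infty(\R^3)$ does not depend on $N$ or $\sigma$. Letting $N\to\infty$ in Proposition \ref{prop:sign}, we obtain
\[
(-1)^n\int\big(f^{+}(t_n)-f^{-}(t_n)\big)\varphi_n\ge2\eps^{3/2}\qquad\text{for every }n\ge0 .
\]
Thus $f^+(t_n)\ne f^-(t_n)$ for all $n$, and $t_n\to0$. Undoing the scaling, we get two $H$-solutions with the datum $g_{n_0}$ of \eqref{eq:data}. This datum has the stated regularity and bound. It converges to $g$ in $L^p_{k_0}$ as $n_0\to\infty$, while the kernel stays fixed. This proves (b).
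\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:V}]
Choose $0\le h\in C_c^\infty(0,\infty)$ with $\int h|\widehat V_0|^2\varrho^3d\varrho=\int|\widehat V_0|^2\varrho^3d\varrho$. For $w$ as in the Main Theorem, set
\[
\widehat V(\xi)=\widehat V_0(\xi)\Big(1+h(|\xi|)\big(w(\xi/|\xi|)-1\big)\Big)^{1/2}.
\]
Then $V$ is real, even and Schwartz. The weight \eqref{eq:wV} is a positive multiple of $w$, and the multiple can be absorbed in the time variable. Since $|\widehat V-\widehat V_0|^2\le|\widehat V_0|^2h\,(w-1)$, we have $\|V-V_0\|_{H^j}^2\le C(V_0,j)\|w-1\|_{L^1}$, which can be made as small as we like.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:H}}\label{app}

In this appendix, constants may depend on the kernel, on the test functions, and on the bounds for mass, energy and entropy.

\emph{Step 1: a dual form of the dissipation.} Let $f$ be admissible, and suppose that \eqref{eq:dual} holds for all smooth $Z$ with a finite number $d$ in place of $D(f)$. We show that
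\begin{equation}\label{eq:step1}
\|\sqrt f\|^2_{H^1(B_R)}\le C(1+d),\qquad D(f)\le d .
\end{equation}
In particular this proves (a).

By the energy and entropy bounds there are $R',\delta>0$ such that, for every line, at least half of the mass of $f$ lies in $B_{R'}$ at distance at least $\delta$ from that line. Let $\kappa\in C_c^\infty(0,\infty)$ take values in $[0,1]$ and equal $1$ on $[\delta,R+R']$. The matrix $\bar A=(\kappa K)*f$ has bounded derivatives, and $\bar A\ge cI$ on $B_R$ by \eqref{eq:Kprop}.

For $X\in C_c^\infty(B_R;\R^3)$, take $Z=\kappa(|z|)\bar A(v)^{-1}X(v)$. Integrating in $v_*$ first, we get
\[
\iint ff_*(\nabla-\nabla_*)\cdot(KZ)=\int f\big(\nabla\cdot X+(\nabla\cdot\bar A)\cdot\bar A^{-1}X\big),\qquad
\iint ff_*|Z|_K^2\le C\int f|X|^2 .
\]
Therefore $|\int f\,\nabla\cdot X|^2\le C(1+d)\int f|X|^2$. This says that the Fisher information of $f$ on $B_R$ is at most $C(1+d)$, which is the first bound in \eqref{eq:step1}. We may now integrate by parts in \eqref{eq:dual} and take the supremum over $Z$. This gives $D(f)\le d$.

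\emph{Step 2: approximate solutions.} For (b), replace $K$ by $\kappa_j(|z|)K$, where $\kappa_j\in C_c^\infty(0,\infty)$ takes values in $[0,1]$ and equals $1$ on $[1/j,j]$. Add $j^{-1}\Delta f$ to the right side of \eqref{eq:landau}. Take smooth positive data with Gaussian tails that converge to $f^{in}$ in $L^1_2$, with converging entropies.

The modified equation is uniformly parabolic, and all velocity derivatives of its coefficients are bounded in terms of the mass. A standard fixed point argument therefore gives a global smooth positive solution $f^j$. Its mass is conserved and its energy grows by $O(t/j)$. It satisfies \eqref{eq:entropy}, \eqref{eq:dual} and Lemma \ref{lem:CS}(a) for the truncated kernel, and \eqref{eq:weak} for that kernel up to an error $O(t/j)$.

\emph{Step 3: passage to the limit.} We treat (b) and (c) together, and write $D^j(t)$ for the dissipation of $f^j(t)$. On bounded time intervals, the energy, the entropy and $\int D^j\,dt$ are uniformly bounded. By Lemma \ref{lem:CS}(a), the functions $t\mapsto\int f^j\varphi$ are equicontinuous for each $\varphi\in C_c^2$. The Dunford--Pettis and Arzel\`a--Ascoli theorems give a subsequence with $f^j(t)\rightharpoonup f(t)$ in $L^1$ for every $t$, where $f$ is weakly continuous. Then also $f^jf^j_*\rightharpoonup ff_*$ in $L^1(\R^6)$.

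It follows that $f(t)$ satisfies \eqref{eq:dual} with $d=\liminf_jD^j(t)$. By \eqref{eq:step1}, $D(f(t))\le\liminf_jD^j(t)$. Fatou's lemma and the lower semicontinuity of $H$ give \eqref{eq:entropy}.

In \eqref{eq:weak}, split the integral with a smooth cutoff at $|z|\sim\delta$. The part away from the diagonal has a bounded integrand and converges. By Lemma \ref{lem:CS}(a), the other part is $O(\delta^{1/2})$, uniformly in $j$ and also for $f$. This proves \eqref{eq:weak}.

Finally, the proof of Lemma \ref{lem:CS} uses only \eqref{eq:entropy}, \eqref{eq:weak} and bounds on the mass and energy. Applying part (b) of that lemma to $\varphi=1$, $v_i$ and $|v|^2$, for which $J[\varphi]=0$, gives the conservation laws. \qed

\end{document}
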